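# Finite canonization: the top of the tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $ER(n;m)$ be the least $N$ such that every function on the $n$-subsets of $\{1,\dots,N\}$ is canonical on some set of size $m$. For fixed $n$ this number is known to be an $(n-1)$-fold exponential of a quantity between $cm^2$ and $Cm^{6n}$. We determine that quantity up to a constant factor for every $n\ge3$. It has order $m^{n/2+1}$ when $n$ is even, and order $m^{(n+1)/2}\log m$ when $n$ is odd.

## §0 Introduction

General background is in [GRS]. Apart from Turán's theorem, everything we use is proved below.

Let $f$ be a function on the $n$-subsets of a linearly ordered set, and call its values *colours*. For $v\subseteq\{1,\dots,n\}$, say that $f$ is *$v$-canonical* on $X$ if, for all $x_1<\dots<x_n$ and $y_1<\dots<y_n$ in $X$,
$$f(x_1,\dots,x_n)=f(y_1,\dots,y_n)\iff x_i=y_i\text{ for all }i\in v.$$
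It is *canonical* on $X$ if this holds for some $v$. Erdős and Rado [ErRa50] proved that $ER(n;m)$ is finite. Put $\beth_0(x)=x$ and $\beth_{k+1}(x)=2^{\beth_k(x)}$. With constants depending on $n$, the following bounds are known.

(i) Lefmann and Rödl [LeRo95] proved $ER(n;m)\ge\beth_{n-1}(cm^2)$ and $ER(2;m)\le2^{Cm^2\log m}$.

(ii) Shelah [Sh96] proved $ER(n;m)\le\beth_{n-1}(Cm^{8(2n-1)})$, which fixes the height of the tower.

(iii) Reiher, Rödl, Sales, Sames and Schacht [RRSSS22] improved this to $\beth_{n-1}(Cm^{6n})$.

See [GHMS26] for a recent account. We improve both sides until they meet. Let
$$\varphi_n(m)=\begin{cases}m^{n/2+1}&\text{if $n$ is even},\\ m^{(n+1)/2}\log m&\text{if $n$ is odd}.\end{cases}$$

**0.1 Theorem.** *For every $n\ge3$ there are $c,C>0$ such that, for all large $m$,*
$$\beth_{n-1}\big(c\,\varphi_n(m)\big)\le ER(n;m)\le\beth_{n-1}\big(C\,\varphi_n(m)\big).$$

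Thus $ER(3;m)=\beth_2(\Theta(m^2\log m))$ and $ER(4;m)=\beth_3(\Theta(m^3))$. In particular, the exponent at the top grows with $n$. We do not settle the case $n=2$; see 2.6.

Several ingredients come from earlier work. The upper bound uses the ramification method of [ErRa52]. The threshold functions carried from one arity to the next are Shelah's functions $h$ from [Sh96]; see also [RRSSS22]. Passing to a popular colour whenever one exists is an idea of [LeRo95]. The lower bound builds on the stepping-up method of [EHR65], on lexicographic products as in [Ab72], and on a random colouring as in Galvin's bound [ErSp74, p. 30]. The new points are a selection of points from both ends of the order, the use of the fact that thresholds depend only on colours, and a stepping-up lemma that turns thresholds back into colours.

## §1 The upper bound

**Notation.** We write $[m]=\{1,\dots,m\}$, and $[X]^k$ for the set of $k$-subsets of $X$, which we list in increasing order. For a set $u$, the inequality $u<y$ means that every member of $u$ is below $y$; in that case $f(u,y)$ means $f(u\cup\{y\})$. We put $X_{>y}=\{x\in X:x>y\}$, and similarly $X_{<y}$. Logarithms are to base 2. Implied constants depend only on $n$, and $m$ is large.

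**1.1 Lemma.** *If $n\ge3$, then $ER(n;m)\le\beth_{n-1}(O(\varphi_n(m)))$.*

**Explanation of the proof.** We lower the arity from $n$ to 2. Each step costs one exponentiation and creates one threshold function. We are left with a colouring of pairs and $n$ questions about triples $x<y<z$:

- Is $f(x,z)=f(y,z)$?
- Is $f(x,y)=f(x,z)$?
- For each of the $n-2$ thresholds, is $z\le h_i(x,y)$?

We then select points from a shrinking reservoir, placing each either to its left or to its right. Each question can be decided at once on one of the two sides, and each undecided question multiplies the number of points needed by $m$. For odd $n$, one side always leaves fewer than $n/2$ questions undecided, and a selection costs a factor $m^{O(1)}$. For even $n$ there can be ties. We show that a tie costs only a constant factor on average.

**1.2 Definition.** A *$(k,r)$-system* on a finite set $V\subseteq\mathbb N$ consists of a function $f$ on $[V]^k$ and real-valued functions $h_1,\dots,h_r$ on the range of $f$. We abbreviate $h_i(f(u))$ to $h_i(u)$.

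A set $X\subseteq V$ is *homogeneous* if $f$ is canonical on $X$ and, for each $i$, the truth value of $y\le h_i(u)$ is the same for all $u\in[X]^k$ and $y\in X$ with $u<y$.

**1.3 Claim.** *Let $t\ge1$, let $S\subseteq\mathbb N$ be finite with $|S|\ge4(8t)^t$, and let $\mathcal H$ be a family of at most $t$ real functions on $S$. Then there are $y\in S$ and $S'\subseteq S_{>y}$ with $|S'|\ge|S|/(4(8t)^t)$ such that every $h\in\mathcal H$ satisfies one of the following:*

(α) $h(y)<\min S'$;

(β) $h(y')\ge\max S'$ *for all* $y'\in S'\cup\{y\}$.

*Proof.* Start with $T=S$. Suppose that an unmarked $h$ satisfies $h\ge\max T'$ throughout some $T'\subseteq T$ with $|T'|\ge|T|/(8t)$. Then replace $T$ by $T'$ and mark $h$. Repeat this as long as possible. At the end, $|T|\ge|S|/(8t)^t\ge4$.

For an unmarked $h$ and $z\in T$, fewer than $|T|/(8t)$ points $y\in T$ satisfy $y<z\le h(y)$. So at least $\binom{|T|}2-|T|^2/8\ge|T|^2/4$ pairs $y<z$ in $T$ have $h(y)<z$ for every unmarked $h$. Take a $y$ that is the smaller member of at least $|T|/4$ such pairs, and let $S'$ be its set of partners. Unmarked functions satisfy (α) and marked ones satisfy (β). $\square_{1.3}$

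**1.4 Claim.** *Let $k\ge3$ and $r\ge0$, and let $M$ be large relative to $k$ and $r$. For every $(k,r)$-system on a set $V$ with $|V|\ge2^{M^{2k+1}}$, there is a $(k-1,r+1)$-system on some $Y\in[V]^M$ all of whose homogeneous sets are homogeneous for the given system.*

*Proof.* We choose $y_1<\dots<y_M$ and $V=S_0\supseteq S_1\supseteq\dots\supseteq S_M$, with $y_j\in S_{j-1}$ and $y_j<\min S_j$. Writing $Y_j=\{y_1,\dots,y_j\}$, we require:

$(*)_1$ For $u\in[Y_{j-1}]^{k-1}$ and $i\in[r]$, either $h_i(u,y_j)<\min S_j$, or $h_i(u,y)\ge\max S_j$ for all $y\in S_j\cup\{y_j\}$.

$(*)_2$ For $u,u'\in[Y_j]^{k-1}$ and $w\in[Y_j]^k$, the truth values of $f(u,y)=f(u',y)$ and of $f(u,y)=f(w)$ do not depend on $y\in S_j$.

At step $j$, Claim 1.3 with $t=(r+1)M^{k-1}$ gives $(*)_1$, and the pigeonhole principle then gives $(*)_2$. Together they divide the size of the set by at most $2^{3M^{2k-1}}$, so all $M$ steps can be made.

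Put $Y=Y_M$, fix $z\in S_M$, and define $g(u)=f(u,z)$ for $u\in[Y]^{k-1}$. For $u<y$ in $Y$, consider the statements
$$P_0(u,y):\ f(u,y)\ne f(u,z),\qquad\qquad P_i(u,y):\ h_i(u,y)<z\quad(i\in[r]).$$
If $P_i(u,y)$ fails, then $P_i(u,y')$ fails for every $y'>y$ in $Y$. For $i=0$ this follows from $(*)_2$ with $w=u\cup\{y\}$, and for $i\ge1$ it follows from $(*)_1$.

Also, if $g(u)=g(u')$ and $u\cup u'<y$, then $f(u,y)=f(u',y)$ by $(*)_2$. Since the $h_i$ depend only on colours, $P_i(u,y)$ and $P_i(u',y)$ are then equivalent, for $0\le i\le r$.

For each colour $c$ of $g$, choose a set $u_c$ of that colour with the least possible maximum. Let $h_i'(c)$ be the largest $y\in Y$ above $u_c$ that satisfies $P_i(u_c,y)$, or $\max u_c$ if there is none. The last two paragraphs show that
$$P_i(u,y)\iff y\le h_i'(g(u))\qquad\text{for all }u<y\text{ in }Y.$$
The new system is $(g,h_0',\dots,h_r')$. Let $X$ be homogeneous for it, with $g$ being $v$-canonical on $X$. Each $P_i$ has a constant truth value on $X$.

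If $P_0$ is false on $X$, then $f(u,y)=g(u)$ there, so $f$ is $v$-canonical on $X$.

Suppose $P_0$ is true on $X$. If $f(u,y)=f(u',y')$ with $y<y'$, apply $(*)_2$ at the step just before $y'$ was chosen. It gives $f(u',z)=f(u,y)=f(u',y')$, contrary to $P_0(u',y')$. By $(*)_2$ again, $f(u,y)=f(u',y)$ if and only if $g(u)=g(u')$. Hence $f$ is $(v\cup\{k\})$-canonical on $X$.

Finally, for $u<y<y'$ in $X$ and $i\in[r]$, condition $(*)_1$ shows that $y'\le h_i(u,y)$ if and only if $P_i(u,y)$ fails. So $X$ is homogeneous for the given system. $\square_{1.4}$

The next claim plays the part of [Sh96, 1.4].

**1.5 Claim.** *Given $t$ interval graphs on a common set of $F(t)=2^t\,t!\,m^{t+1}$ vertices, there is a set of $m$ vertices that is complete or independent in each of them.*

*Proof.* We use induction on $t$, the case $t=0$ being trivial. If one graph has a clique of size $F(t-1)$, apply the induction hypothesis to the other graphs on that clique.

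Otherwise, order the intervals of any one graph by their left endpoints. A vertex and its earlier neighbours form a clique, so there are at most $F(t-1)-2$ such neighbours. The union of the graphs therefore has average degree at most $2tF(t-1)-1$. By Turán's theorem it has an independent set of size at least $F(t)/(2tF(t-1))=m$. $\square_{1.5}$

**1.6 Claim.** *Let $n\ge3$. If a $(2,n-2)$-system on $V$ has no homogeneous set of size $m$, then $\log|V|=O(\varphi_n(m))$.*

*Proof.* Put
$$r=n-2,\qquad d=\lceil n/2\rceil-1,\qquad L=m^{n+2},\qquad\varepsilon=L^{-4},\qquad\eta=2^{-n-1}.$$

**The process.** We keep a nonempty *reservoir* $S$, initially $V$. We also keep sets $A,D$ lying below $S$ and sets $B,Q$ lying above $S$, all initially empty. A move replaces $S$ by a subset. It may also *select* one point of the old reservoir and put it into one of these four sets.

A point of $A$ is either *permanent* or *provisional*. Whenever a point becomes permanent, all other provisional points are removed from $A$. No other removals take place. We maintain:

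$(*)_3$ For $a,a'\in A$, the truth value of $f(a,y)=f(a',y)$ does not depend on $y\in S$.

Each $a\in A$ has *tests* $(a,0),\dots,(a,r)$, and each $b\in B$ has one test $(b,0)$. A set $T\subseteq S$ *passes* a test $(x,0)$ if $f(\{x,y\})$ is the same for all $y\in T$. For $i\ge1$, it passes $(a,i)$ if $h_i(a,y)\ge\max T$ for all $y\in T$. Subsets of a passing set also pass.

A test is *open* until we *close* it, which we do only when the reservoir passes it. Each point $x$ of $A\cup B$ will also carry a *label* $J(x)\subseteq\{*,0,1,\dots,r\}$, which lists its undecided questions.

As long as $|S|\ge4$ and fewer than $L$ moves have been made, we make the first available move below.

*Move 1.* Suppose there are $x\in S$ and a colour $c$ such that at least $\varepsilon|S|$ points $y\in S_{>x}$ have $f(x,y)=c$. The set $\{i:y\le h_i(c)\}$ takes at most $r+1$ values on these points. Keep the largest class as the new reservoir, and put $x$ into $D$.

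*Move 2.* Suppose some $T\subseteq S$ with $|T|\ge\varepsilon|S|$ passes an open test. Replace $S$ by $T$ and close that test. If it is a test $(a,i)$ of a provisional point, delete $i$ from $J(a)$ and make $a$ permanent.

Suppose that neither move is available. Call a pair $x<y$ in $S$ *bad* if one of the following holds, and *good* otherwise.

(a) For some $a\in A$ with $(a,0)$ open, $f(a,x)$ is the colour of a pair from $A$; or for some $b\in B$ with $(b,0)$ open, $f(y,b)$ is the colour of a pair from $B$.

(b) For some open test $(a,i)$ with $i\ge1$, we have $h_i(a,x)\ge y$ or $h_i(a,y)\ge\max S$.

(c) For some $b\in B\cup Q$, we have $f(x,y)=f(x,b)$.

Since Move 2 is unavailable, (a) holds for at most $L^3\varepsilon|S|^2$ pairs. Both $\{x\in S:x<y\le h_i(a,x)\}$, for fixed $y$, and $\{y\in S:h_i(a,y)\ge\max S\}$ pass the test $(a,i)$. So (b) holds for at most $2rL\varepsilon|S|^2$ pairs. Since Move 1 is unavailable, (c) holds for at most $L\varepsilon|S|^2$ pairs. Hence at least $|S|^2/4$ pairs are good.

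Call a good pair *old* if $f(x,y)=f(a,y)$ for some $a\in A$, and *new* otherwise. Associate with it the set
$$U=\{i\in[r]:h_i(x,y)\ge\max S\}.$$
Choose a family $P$ of at least $\eta|S|^2$ good pairs that have the same $U$ and are all old or all new. Define
$$\begin{array}{lll}\text{new case:}&J^+=\{0\}\cup([r]\setminus U),&J^-=\{0\}\cup U;\\[2pt]\text{old case:}&J^+=\{*,0\}\cup([r]\setminus U),&J^-=U.\end{array}$$
In both cases $|J^+|+|J^-|=n$. So exactly one of the next three moves applies.

*Move 3: $|J^+|<n/2$, or $|J^+|=n/2$ and the pairs are new.* Choose $x$ with at least $\eta|S|$ partners $y>x$ in $P$. In the new case, these partners form the new reservoir. In the old case, keep only a fraction at least $1/L$ of them, for which $f(x,y)=f(a,y)$ holds with one fixed $a\in A$.

Put $x$ into $A$; this preserves $(*)_3$. Close the tests $(x,i)$ with $i\in U$, and set $J(x)=J^+$. The point $x$ is permanent if $|J^+|<n/2$, and provisional otherwise.

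*Move 4: $|J^-|<n/2$.* Choose $y$ with at least $\eta|S|$ partners $x<y$ in $P$. Keep a fraction at least $(L+1)^{-r}$ of them on which none of the sets $\{b\in B:b\le h_i(x,y)\}$, $i\in[r]$, depends on $x$. In the old case, keep a further fraction at least $1/L$ on which $f(x,y)=f(a,y)$ for one fixed $a\in A$.

The remaining points form the new reservoir. Put $y$ into $B$ and set $J(y)=J^-$. In the old case, close $(y,0)$.

*Move 5: $|J^+|=n/2$ and the pairs are old.* Here $|U|=n/2$. For each $(x,y)\in P$, choose a *witness* $a\in A$ with $f(x,y)=f(a,y)$. Then $h_i(x,y)=h_i(a,y)$ for all $i$. By (b) and the meaning of a closed test,

$(*)_4$ $\quad U=\{i\in[r]:(a,i)\text{ is closed}\}$.

A provisional point has exactly $n/2-1$ closed tests, so every witness is permanent.

Call a move an *event* if it makes a point permanent or closes a test of a permanent point. Each event concerns exactly one point. A permanent point has *age* $\tau$ if the last event concerning it is the $\tau$-th most recent event.

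Distinct points have distinct ages, and $\sum_{\tau\ge1}2^{-\tau}=1$. So some point $a$, of age $\tau$ say, is the witness for at least $2^{-\tau}|P|$ pairs. Choose $y$ with at least $2^{-\tau}\eta|S|$ partners $x<y$ among these pairs. Make these partners the new reservoir, and put $y$ into $Q$. We say that this move *spans* the $\tau$ most recent events.

This completes the description. All permanent points and all points of $B$ have labels of size at most $d$. The following estimates hold at every moment of the process.

**First estimate: $|D|<2^rm^2$.** Each $x\in D$ has a single colour $c(x)$ to all later points of $D$. The set $\{i:y\le h_i(c(x))\}$ is also the same for all those later points $y$; it was fixed when $x$ was selected.

Among $2^rm^2$ points of $D$, there are $m^2$ that share this set. Among those there are $m$ on which $c$ is constant or injective. They form a homogeneous set, which is impossible.

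**Second estimate: there are $O(m^{d+1})$ permanent points and fewer than $2^rm$ provisional points.** Define graphs on $A$ as follows. For $a<a'$ and $0\le i\le r$, join $a$ and $a'$ in $G_i$ if $(a,i)$ was open when $a'$ was selected. Join them in $G_*$ if $f(a,y)=f(a',y)$ for $y\in S$.

In $G_i$, the larger neighbours of $a$ form an initial segment of $A_{>a}$. The graph $G_*$ is a disjoint union of cliques. So all these graphs are interval graphs. We claim:

$(*)_5$ If $X\subseteq A$ is complete or independent in each of these graphs, then $X$ is homogeneous.

Take $a<a'<a''$ in $X$ and $i\ge1$. If $aa'\notin G_i$, then $a'$ and $a''$ came from a reservoir that passes $(a,i)$, so $a''\le h_i(a,a')$. If $aa'\in G_i$, then $a''>h_i(a,a')$ by (b), because $(a',a'')$ was a good pair when $a'$ was selected. So the thresholds behave as required.

By $(*)_3$, applied just after $a'$ was selected, $f(a,a'')=f(a',a'')$ if and only if $aa'\in G_*$.

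If $X$ is independent in $G_0$, the colour of a pair in $X$ depends only on its smaller point. Then $f$ is $\emptyset$-canonical or $\{1\}$-canonical on $X$, according to $G_*$. If $X$ is complete in $G_0$, then by (a) pairs in $X$ with different larger points have different colours. Then $f$ is $\{2\}$-canonical or $\{1,2\}$-canonical on $X$. This proves $(*)_5$.

Now consider the permanent points with a given label $J$. They are independent in $G_i$ for every $i\in\{0,\dots,r\}\setminus J$. Indeed, the test $(a,i)$ was closed by the time $a$ became permanent, and every larger permanent point was selected after that time. If $*\notin J$, they were all selected from new pairs, so they are also independent in $G_*$. At most $d$ graphs remain. By 1.5 and $(*)_5$, there are $O(m^{d+1})$ such points.

The provisional points with a given label are independent in $G_*$, and none of their tests has been closed since the move that selected them. So they are complete or independent in every graph, and there are fewer than $m$ of them. There are at most $2^r$ labels for provisional points, which proves the estimate.

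**Third estimate: $|B|=O(m^{d+1})$.** Let $b<b'$ be in $B$, so that $b'$ was selected first. Join them in $H_0$ if $(b',0)$ was open when $b$ was selected. For $i\in[r]$, join them in $H_i$ if $b'\le h_i(x,b)$ for the points $x$ of the reservoir just after $b$ was selected.

In $H_0$, the smaller neighbours of $b'$ form a final segment of $B_{<b'}$. In $H_i$, the larger neighbours of $b$ form an initial segment of $B_{>b}$. So these are interval graphs.

Suppose $X\subseteq B$ is complete or independent in each of them. For $x<y<z$ in $X$, we have $z\le h_i(x,y)$ if and only if $yz\in H_i$. We also have $f(x,y)\ne f(x,z)$, by (c).

If $X$ is independent in $H_0$, the colour of a pair in $X$ depends only on its larger point, so $f$ is $\{2\}$-canonical on $X$. If $X$ is complete in $H_0$, then by (a) pairs with different smaller points have different colours, so $f$ is $\{1,2\}$-canonical on $X$. In both cases $X$ is homogeneous.

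The points of $B$ with a given label $J$ are independent in $H_i$ for every $i\in\{0,\dots,r\}\setminus J$. For $i=0$, their tests were closed on selection. For $i\ge1$, when $b$ was selected we had $h_i(x,b)<\max S$, and all previously selected points of $B$ lay above $S$. Now apply 1.5.

**Fourth estimate: each event is spanned by fewer than $2^rm$ moves.** Otherwise some event is spanned by $m$ moves with the same set $U$. Let $X\subseteq Q$ consist of the points they select. Then $X$ is contained in the reservoir $S^*$ that was present just after this event.

Take $x<y<z$ in $X$, and let $a$ be the witness used when $y$ was selected. Then $f(x,y)=f(a,y)$, so the colour of a pair in $X$ depends only on its larger point. By (c), $f(x,y)\ne f(x,z)$. Hence $f$ is $\{2\}$-canonical on $X$.

Let $i\in U$. By $(*)_4$, the test $(a,i)$ was closed when $y$ was selected. No event concerning $a$ occurred between the spanned event and that selection. So $S^*$ already passed $(a,i)$, and
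$$h_i(x,y)=h_i(a,y)\ge\max S^*\ge z.$$
If $i\notin U$, then $h_i(x,y)<\max S<z$, where $S$ is the reservoir from which $y$ was selected. Thus $X$ is homogeneous, a contradiction.

**Conclusion.** Let $p=O(m^{d+1})$ be the number of permanent points. There are at most $(r+2)p$ events. Move 2 is either an event or closes a test of a point in $B$, so it occurs $O(m^{d+1})$ times.

Provisional points lose that status only when some point becomes permanent. So at most $2^rm(p+1)$ provisional points are ever selected. By the fourth estimate, the sum of the ages $\tau$ over all instances of Move 5 is at most $2^rm(r+2)p$. This also bounds the number of those instances.

The total number of moves is therefore $O(m^{d+2})$, which is less than $L$. So the process ends with $|S|<4$. The total decrease of $\log|S|$ is bounded as follows.

| Moves | Decrease per move | Total decrease |
|---|---|---|
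| Move 1 | $O(\log m)$ | $O(m^2\log m)$ |
| Moves 2 and 4, and Move 3 with $x$ permanent | $O(\log m)$ | $O(m^{d+1}\log m)$ |
| Move 3 with $x$ provisional | $O(1)$ | $O(m^{d+2})$ |
| Move 5 | $O(\tau)$ | $O(m^{d+2})$ |

If $n$ is odd, the last two rows do not occur, and $d+1=(n+1)/2\ge2$. If $n$ is even, then $d+2=n/2+1\ge3$. In both cases the sum is $O(\varphi_n(m))$. $\square_{1.6}$

**1.7 Proof of Lemma 1.1.** By 1.6, there is an integer $M_2=2^{\Theta(\varphi_n(m))}$ such that every $(2,n-2)$-system on $M_2$ points has a homogeneous set of size $m$. For $3\le k\le n$, put $M_k=2^{M_{k-1}^{2k+1}}$.

By 1.4 and induction, every $(k,n-k)$-system on $M_k$ points has a homogeneous set of size $m$. Taking $k=n$ gives $ER(n;m)\le M_n$. Since $\beth_j(x)^t\le\beth_j(tx)$ for integers $j,t\ge1$ and real $x\ge1$, we have $M_n\le\beth_{n-1}(O(\varphi_n(m)))$. $\square_{1.1}$

## §2 The lower bound

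**Notation.** Words of equal length over an ordered alphabet are ordered lexicographically. For distinct words $x,y$, let $\delta(x,y)$ be the first position at which they differ. Let $x|j$ be the prefix of $x$ of length $j$. For $x<y<z$ we have
$$\delta(x,z)=\min\{\delta(x,y),\delta(y,z)\}.$$
For binary words, the two numbers on the right are distinct. The *$\delta$-sequence* of $x_1<\dots<x_k$ is $\delta(x_1,x_2),\dots,\delta(x_{k-1},x_k)$.

**2.1 Lemma.** *If $n\ge3$, then $ER(n;m)\ge\beth_{n-1}(c\,\varphi_n(m))$ for some $c=c(n)>0$.*

**Explanation of the proof.** We reverse the reduction of §1. When the arity goes up by one, a threshold can be stored in the colouring, by appending to the colour a prefix of one of the points. A canonical set must then respect that threshold. Stepping up treats the two directions of the order symmetrically, so we need thresholds on both sides.

For pairs, we use a lexicographic power whose positions are grouped into blocks on $\lfloor n/2\rfloor$ scales. The $n-2$ thresholds, together with the colouring, detect the scale on which a triple splits.

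**2.2 Definition.** A *$(k;a,b)$-frame* on a finite ordered set $V$ consists of a function $f$ on $[V]^k$ and, for each colour $c$ in its range,

- a nonincreasing function $\lambda_c:V\to\{0,\dots,a\}$, and
- a nondecreasing function $\rho_c:V\to\{0,\dots,b\}$,

such that $\lambda_{f(u)}(\min u)=\rho_{f(u)}(\max u)=0$ for all $u\in[V]^k$.

A set $X\subseteq V$ is *uniform* if:

(α) $f$ is canonical on $X$;

(β) $\lambda_{f(u)}(y)$ is the same for all $u\in[X]^k$ and $y\in X$ with $y<\min u$;

(γ) $\rho_{f(u)}(y)$ is the same for all $u\in[X]^k$ and $y\in X$ with $y>\max u$.

The frame is *$m$-free* if it has no uniform set of size $m$.

Reversing the order turns an $m$-free $(k;a,b)$-frame into an $m$-free $(k;b,a)$-frame. For $a=b=0$, a set is uniform exactly when $f$ is canonical on it.

**2.3 Claim.** *Let $k\ge2$ and $a,b\ge0$. Suppose that $[M]$ carries an $m$-free $(k;a,b+1)$-frame and an $m$-free $(k;b,a+1)$-frame. Then $\{0,1\}^M$ carries a $(2m+2^k)$-free $(k+1;a,b)$-frame.*

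*Proof.* Let $(g,\lambda,\rho)$ be the first of the two frames. For a colour $c$ of $g$, let $\theta(c)$ be the largest $j\in[M]$ with $\rho_c(j)\le b$. By 2.2, $\theta(g(w))\ge\max w$ for every $w\in[M]^k$.

We define a frame $(f,\lambda',\rho')$ on $\{0,1\}^M$. Let $x_1<\dots<x_{k+1}$ have $\delta$-sequence $d_1,\dots,d_k$. Call this tuple *increasing* or *decreasing* if its $\delta$-sequence is.

*Increasing tuples.* Put $c=g(d_1,\dots,d_k)$, $\theta=\theta(c)$ and $p=x_{k+1}|\theta$. Give the tuple the colour $\gamma=(+,c,p)$, and define
$$\lambda'_\gamma(y)=\begin{cases}\lambda_c(\delta(y|\theta,p))&\text{if }y|\theta<p,\\0&\text{otherwise},\end{cases}\qquad\rho'_\gamma(y)=\begin{cases}b-\rho_c(\delta(y|\theta,p))&\text{if }y|\theta>p,\\0&\text{otherwise}.\end{cases}$$
These functions depend only on $\gamma$, and they have the required ranges. They are monotone in the required directions, because $\delta(y|\theta,p)$ does not increase as $y|\theta$ moves away from $p$. Also $\rho'_\gamma(x_{k+1})=0$, and $\lambda'_\gamma(x_1)=\lambda_c(d_1)=0$ since $d_1\le\theta$.

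*Decreasing tuples.* Complementing all bits reverses the order, preserves $\delta$, and makes these tuples increasing. Apply the same construction to the complemented tuple, using the second frame and the tag $-$ in place of $+$. Then transport the two functions back by complementation, which exchanges their roles.

*Other tuples.* Colour such a tuple by its sequence of signs $\operatorname{sgn}(d_{i+1}-d_i)$, $1\le i<k$. These colours are taken to be distinct from the previous ones, and their functions $\lambda'$ and $\rho'$ are zero.

Suppose $X$ is uniform, $|X|=2m+2^k$, and $f$ is $v$-canonical on $X$. We first show:

$(*)_6$ Some $m+1$ points of $X$ have a monotone $\delta$-sequence.

Let $k\ge3$. If $v=\emptyset$, all $(k+1)$-tuples in $X$ have the same sequence of signs. Comparing two successive windows of $k+1$ consecutive points shows that this sequence is constant.

If $v\ne\emptyset$, all tuples in $X$ of a given colour share a point. By deleting at most $2^{k-1}$ points, we can therefore destroy all tuples that are neither increasing nor decreasing.

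In both cases we obtain at least $2m+2^{k-1}$ points all of whose $(k+1)$-tuples are increasing or decreasing. Since $k\ge3$, the whole $\delta$-sequence of these points is monotone.

Now let $k=2$, so that every triple is increasing or decreasing. If the $\delta$-sequence of $X$ has no interior local minimum, then it rises and afterwards falls, and the longer part gives $(*)_6$.

Otherwise there are $w<x<y<z$ in $X$ with $\delta(x,y)$ smaller than both $\delta(w,x)$ and $\delta(y,z)$. Then
$$f(w,y,z)=f(x,y,z),\qquad f(w,x,y)=f(w,x,z),$$
so $v\subseteq\{2\}$. Hence whether a triple in $X$ is increasing depends only on its middle point. Of the $2m+2$ interior points of $X$, some $m+1$ give the same answer. This proves $(*)_6$.

By symmetry, we may assume that $x_1<\dots<x_{m+1}$ in $X$ have an increasing $\delta$-sequence $d_1<\dots<d_m$. Then $\delta(x_i,x_j)=d_i$ for $i<j$. We show that $W=\{d_1,\dots,d_m\}$ is uniform for $(g,\lambda,\rho)$, which is a contradiction.

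Write $z=x_{m+1}$. For $I\in[\{1,\dots,m\}]^k$, put $x_I=\{x_i:i\in I\}$ and $c_I=g(\{d_i:i\in I\})$. For $\max I<j\le m+1$ we have
$$f(x_I,x_j)=\big(+,\ c_I,\ x_j|\theta(c_I)\big).$$

(α) We have $f(x_I,z)=f(x_{I'},z)$ if and only if $c_I=c_{I'}$. So $g$ is $(v\cap[k])$-canonical on $W$.

(β) If $j<\min I$, then $\delta(x_j,z)=d_j\le\theta(c_I)$. Hence $\lambda_{c_I}(d_j)=\lambda'_{f(x_I,z)}(x_j)$, which does not depend on $I$ or $j$.

(γ) If $\max I<j\le m$, then
$$\rho_{c_I}(d_j)=b+1\iff d_j>\theta(c_I)\iff f(x_I,x_j)=f(x_I,z)\iff k+1\notin v.$$
So if $k+1\notin v$, all the values $\rho_{c_I}(d_j)$ equal $b+1$. If $k+1\in v$, then always $d_j\le\theta(c_I)$, and $\rho_{c_I}(d_j)=b-\rho'_{f(x_I,x_j)}(z)$. This again does not depend on $I$ or $j$. $\square_{2.3}$

**2.4 Claim.** *Let $n\ge3$, $a+b=n-2$ and $t\ge6$. Put $s=\lfloor n/2\rfloor$. Let $q=t$ if $n$ is odd and $q=2$ if $n$ is even, and put $K=\lfloor q^{t/4}\rfloor$. Then there is a $(2t+2)$-free $(2;a,b)$-frame on $K^{t^s}$ points.*

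*Proof.* There is a colouring $\chi$ of the pairs from $[K]$ with $q$ colours such that:

$(*)_7$ On no set of size $t$ does the $\chi$-colour of a pair depend only on its larger point.

Indeed, for a uniformly random colouring, the expected number of such sets is at most $K^tq^{-\binom{t-1}2}<1$.

Let $V$ be the set of words of length $t^s$ over $[K]$, and write $x_\ell$ for the letter of $x$ in position $\ell$. For $0\le i\le s$, divide the positions into consecutive *$i$-blocks* of length $t^i$. Let $\alpha_i(\ell)$ be the number of positions before the $i$-block containing $\ell$, and let $\beta_i(\ell)$ be the last position of that block.

For $x<y<z$ in $V$, put $\ell=\delta(x,y)$ and $\ell'=\delta(y,z)$. Let $i$ be least such that $\ell$ and $\ell'$ lie in a common $i$-block. Define $\sigma(x,y,z)=i$ if $\ell\le\ell'$, and $\sigma(x,y,z)=-i$ otherwise. Then:

$(*)_8$ If $\sigma$ has a constant nonzero value $\pm i$ on the triples of $X$, then $|X|\le t+1$.

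This is because the $\delta$-sequence of $X$ is then monotone, stays in one $i$-block, and meets each $(i-1)$-block at most once.

Our colourings will have the form
$$f(x,y)=\big(\ell,\ p,\ \chi(x_\ell,y_\ell)\big),\qquad\ell=\delta(x,y),$$
where $p$ is a prefix of $y$. Given such a colour and $i\in[s]$, define three functions $V\to\{0,1\}$, whenever $p$ is long enough for the definition to make sense:
$$\begin{aligned}R_i^-(w)=1&\iff w|\alpha_{i-1}(\ell)>p|\alpha_{i-1}(\ell),\\R_i^+(w)=1&\iff w|\beta_{i-1}(\ell)>p|\beta_{i-1}(\ell),\\\Lambda_i(w)=1&\iff w|\alpha_{i-1}(\ell)<p|\alpha_{i-1}(\ell).\end{aligned}$$
For the colour $f(x,y)$, the first two are nondecreasing and vanish at $y$. The third is nonincreasing and vanishes at $x$. So we obtain a frame by taking $\rho$ to be a sum of $b$ functions $R_i^\pm$, and $\lambda$ to be a sum of $a$ functions $\Lambda_i$.

For $x<y<z$ and $\sigma=\sigma(x,y,z)$, the definitions give
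$$\begin{aligned}&\text{for the colour }f(x,y):&&R_i^-(z)=1\iff\sigma\le-i,\qquad R_i^+(z)=1\iff\sigma<i;\\&\text{for the colour }f(y,z):&&\Lambda_i(x)=1\iff\sigma\ge i.\end{aligned}$$
Thus all summands of $\rho_{f(x,y)}(z)$ are nonincreasing functions of $\sigma$, and all summands of $\lambda_{f(y,z)}(x)$ are nondecreasing functions of $\sigma$. On a uniform set both sums are constant, so each summand is constant.

By reversing the order, we may assume $a\le b$. Then either $b\ge s$, or $n$ is even and $a=b=s-1$. In each case we define the frame, take a uniform set $X$ on which $f$ is $v$-canonical, and show that $|X|\le2t+1$.

*Case 1: $b\ge s$.* Put $e=1$ if $n$ is odd and $e=2$ if $n$ is even. Then $e\le s$, $\ a+(b-s)=s-e$, and $t^{e-1}q\le2t$. Take $p=y|\beta_{s-1}(\ell)$.

Split the indices $e,\dots,s-1$ into a set $I_1$ of size $a$ and a set $I_2$ of size $b-s$. Put
$$\lambda=\sum_{i\in I_1}\Lambda_i,\qquad\rho=\sum_{i=1}^sR_i^-+\sum_{i\in I_2}R_i^+.$$
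By the choice of $p$, for $x<y<z$ we have $f(x,y)=f(x,z)$ if and only if $\sigma(x,y,z)=s$. As $f$ is canonical on $X$, this statement has a constant truth value on $X$.

So each of the statements $\sigma\le-i$ (for $1\le i\le s$) and $\sigma\ge i$ (for $e\le i\le s$) has a constant truth value on $X$. If one of them is true, then $\sigma$ is a nonzero constant, and $(*)_8$ applies.

Otherwise $0\le\sigma<e$ throughout $X$. Then all values of $\delta$ on $X$ lie in one $(e-1)$-block, and hence in one $(s-1)$-block. With $z=\max X$, the colour $f(x,z)$ therefore takes at most $t^{e-1}q\le2t$ values as $x$ ranges over $X_{<z}$. If $1\in v$, these colours are distinct, so $|X|\le2t+1$.

If $1\notin v$, then $f(x,z)=f(y,z)$ for all $x<y<z$ in $X$. This gives $\delta(x,z)=\delta(y,z)$, so $\sigma\le0$, and hence $\sigma=0$. Thus $\delta$ has a single value $\ell$ on $X$. The letters $x_\ell$, $x\in X$, are distinct, and on them $\chi$ depends only on the larger point. By $(*)_7$, $|X|<t$.

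*Case 2: $n$ is even and $a=b=s-1$.* Take $p=y|\alpha_1(\ell)$, and put
$$\lambda=\sum_{i=2}^s\Lambda_i,\qquad\rho=\sum_{i=2}^sR_i^-.$$
Either $\sigma$ is a nonzero constant on $X$, and $(*)_8$ applies, or $|\sigma|\le1$ throughout $X$.

In the second situation, all values of $\delta$ on $X$ lie in one 1-block, and all pairs in $X$ have the same $p$. So at most $2t$ colours occur on $X$. If $v\ne\emptyset$, at least $|X|-1$ colours occur, and hence $|X|\le2t+1$. If $v=\emptyset$, then $\delta$ has a single value $\ell$ on $X$, and $\chi$ is constant on the pairs of letters $x_\ell$, $x\in X$. By $(*)_7$, $|X|<t$. $\square_{2.4}$

**2.5 Proof of Lemma 2.1.** With the notation of 2.4, put $M=K^{t^s}$. Then
$$\log M=\Theta(t^{s+1}\log q)=\Theta(\varphi_n(t)).$$
Let $m_2=2t+2$ and $m_{k+1}=2m_k+2^k$. For $2\le k\le n$ and all $a,b\ge0$ with $a+b=n-k$, there is an $m_k$-free $(k;a,b)$-frame on $\beth_{k-2}(M)$ points. For $k=2$ this is 2.4, and the induction step is 2.3.

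Taking $k=n$ gives $ER(n;m_n)>\beth_{n-1}(\log M)$. Since $m_n=O(t)$, for each large $m$ we can choose $t=\Theta(m)$ with $m_n\le m$. $\square_{2.1}$

Lemmas 1.1 and 2.1 together prove Theorem 0.1.

**2.6 Remark.** For $n=2$ the same arguments recover only the bounds $2^{cm^2}\le ER(2;m)\le2^{Cm^2\log m}$ of [LeRo95]. In that case Move 1 is the only source of the logarithm in 1.6. Since $ER(2;m)$ is at least the $(m-2)$-colour Ramsey number of $K_m$, removing the logarithm would bound that Ramsey number by $2^{O(m^2)}$. As far as we know, it is open whether such a bound holds.
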